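\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}{Claim}[thm]
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\PIC}{\mathrm{C}_{\mathrm{PIC2}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Ricci flows without upper curvature bounds]
{Uniqueness of non-negatively curved Ricci flows without upper curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complete Ricci flow with non-negative sectional curvature has an initial distance function and is determined by it. No upper curvature bound, growth condition or non-collapsing is assumed. As a consequence, Ricci flow is well posed in the class of complete manifolds with non-negative complex sectional curvature, and a complete non-negatively curved three-manifold has exactly one complete Ricci flow. We also remove the assumption of bounded curvature from Hamilton's Harnack inequality.
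\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow on a smooth manifold $M^n$ is a family of Riemannian metrics solving Hamilton's equation \cite{Ham82}
\[
\partial_t g(t)=-2\Ric(g(t)).
\]
We call the flow complete if every $g(t)$ is complete.

On open manifolds, the existence theory for this equation is well ahead of the uniqueness theory. Cabezas-Rivas and Wilking \cite{CW} proved that every complete metric of non-negative complex sectional curvature can be flowed, however its curvature grows and however it collapses at infinity. They also found a complete non-negatively curved flow in dimension three whose curvature is unbounded at every time. To our knowledge, it has remained open whether their flows are determined by the initial metric, even when $n=3$.

Flower, Lee and Schulze \cite{FLS} recently proved that a complete flow with $\sec\geq0$ is determined by its initial distance function, provided that
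\begin{equation}\label{eqn:alpha}
\sup_M|\Rm(g(t))|\leq \alpha t^{-1}.
\end{equation}
Our main theorem says that the sign of the curvature alone is enough.

\begin{thm}\label{thm:main}
Let $g(t)$, $t\in(0,T]$, be a complete Ricci flow on $M$ with $\sec(g(t))\geq0$.
\begin{enumerate}
\item[(i)] As $t\searrow0$, the distances $d_{g(t)}$ converge locally uniformly to a distance $d_0$ which induces the topology of $M$.
\item[(ii)] Let $\tilde g(t)$, $t\in(0,T]$, be another such flow on $\tilde M$, with initial distance $\tilde d_0$. Then every isometry $\Phi:(M,d_0)\to(\tilde M,\tilde d_0)$ is a diffeomorphism, and $\Phi^*\tilde g(t)=g(t)$ on $(0,T]$.
\end{enumerate}
\end{thm}

\begin{rem}
(a) Theorem~\ref{thm:main} is an analogue of Widder's theorem \cite{Wid} that a non-negative solution of the heat equation has an initial trace and is determined by it, with no condition on its growth.\\
(b) For singular initial data some curvature hypothesis is necessary. Angenent--Knopf \cite{AK} and Deruelle--Ozuch--Schulze \cite{DOS} give distinct flows coming out of the same cone.
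\end{rem}

The theorem is new already for smooth initial data. Let $\PIC$ be the cone of curvature tensors with non-negative complex sectional curvature. It contains the non-negative curvature operators, and its elements have $\sec\geq0$. In dimension three these three conditions coincide.

\begin{thm}\label{thm:smooth}
Let $(M^n,g_0)$ be a smooth complete manifold with $\Rm(g_0)\in\PIC$.
\begin{enumerate}
\item[(i)] Any complete Ricci flow from $g_0$ with $\sec\geq0$ agrees with the flow of Cabezas-Rivas and Wilking for as long as both are defined.
\item[(ii)] If $n=3$, then any two complete Ricci flows from $g_0$ agree for as long as both are defined. No assumption is made on their curvature.
\end{enumerate}
\end{thm}

These flows depend continuously on their initial data. Only one ball is required not to collapse.

\begin{thm}\label{thm:stab}
Given $n$ and $v>0$, there is $t_0>0$ with the following property. Let $(M_j^n,g_j,x_j)$ be complete manifolds with $\Rm(g_j)\in\PIC$ and $\Vol\, B_{g_j}(x_j,1)\geq v$, converging to $(X,d,x)$ in the pointed Gromov--Hausdorff sense. Then their flows exist on $[0,t_0]$. On $(0,t_0]$ the whole sequence converges, in the pointed smooth sense, to the unique complete Ricci flow with $\sec\geq0$ whose initial metric space is $(X,d)$.
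\end{thm}

Our last theorem concerns the differential Harnack inequality. Hamilton \cite{Ham93} proved it for non-negative curvature operator and Brendle \cite{Bre} for $\PIC$, in both cases for flows of bounded curvature.

\begin{thm}\label{thm:harnack}
Every complete Ricci flow $g(t)$, $t\in(0,T]$, with $\Rm(g(t))\in\PIC$ satisfies
\begin{equation}\label{eqn:harnack}
\partial_t\scal+\frac{\scal}{t}+2\langle\nabla\scal,X\rangle+2\Ric(X,X)\geq0
\end{equation}
for all tangent vectors $X$. If the curvature operator is non-negative, then Hamilton's matrix Harnack inequality holds as well.
\end{thm}

For closed manifolds, uniqueness goes back to Hamilton \cite{Ham82} and DeTurck \cite{DeT}. Chen--Zhu \cite{CZ} treated complete flows of bounded curvature. Kotschwar \cite{Kot} allowed a controlled growth of the curvature for uniformly equivalent metrics, and Lee \cite{Lee} proved uniqueness under \eqref{eqn:alpha}. On surfaces, Topping \cite{Top} needs no curvature assumption at all. Theorem~\ref{thm:smooth}(ii) was known when $g_0$ has bounded curvature, by Chen \cite{Che}, and when $g_0$ is uniformly non-collapsed, by Lee \cite{Lee}.

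For singular initial data on surfaces we refer to Richard \cite{Ric} and Topping--Yin \cite{TY}. In higher dimensions the closest results are \cite{FLS} and Flower's theorem for Reifenberg Alexandrov spaces \cite{Flo}; see also the stability theory of Chan--Lavoyer--Lee \cite{CLL}. Under \eqref{eqn:alpha}, part (i) of Theorem~\ref{thm:main} is due to Simon--Topping \cite{ST}.

\medskip
\noindent{\bf Outline of proof.}
The final step of our argument is taken from \cite{FLS}. One evolves $\Phi$ to a $1$-Lipschitz harmonic map heat flow, using a computation of Bamler--Brendle \cite{BB}. One evolves a Busemann function to convex solutions $u,\tilde u$ of the heat equation, and compares the integrals of $e^{-u}$ and $e^{-\tilde u}$. In \cite{FLS}, the bound \eqref{eqn:alpha} is what controls the distortion of distances, preserves convexity and produces the map. We replace it in each of these roles.

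The main new estimate is
\begin{equation}\label{eqn:intro-dist}
d_0(x_0,y)\leq 2d_{g(t)}(x_0,y)+C\sqrt t\qquad\text{for all }y\in M.
\end{equation}
Here $C$ and the range of $t$ depend only on $n$ and the volume of the unit ball about $x_0$. Since nothing is known about the curvature near $y$, we argue topologically. We transport a map of degree one into $\mathbb S^n$ from a neighbourhood of $x_0$ towards $y$, at a fixed cost in its Lipschitz constant. The heat equation preserves both the Lipschitz constant and the degree. The region carrying the degree therefore cannot be swept away by the flow, and this gives \eqref{eqn:intro-dist}. Together with Guth's bound for the Urysohn width, it proves Theorem~\ref{thm:main}(i).

Convexity is then preserved by an $L^1$ argument. The unbounded reaction term in the evolution of the Hessian is cancelled by the evolution of the volume form, and \eqref{eqn:intro-dist} shows that nothing enters from infinity. Finally, we use $\tilde u$ as a potential which confines the harmonic map heat flow to a compact set. We remove the potential by estimates that do not involve the size of either curvature.

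Estimates for the heat equation are collected in \S\ref{sec:heat}, and \eqref{eqn:intro-dist} is proved in \S\ref{sec:dist}. The convex solution is built in \S\ref{sec:convex} and the map in \S\ref{sec:map}. Theorems~\ref{thm:main} and~\ref{thm:smooth} are completed in \S\ref{sec:unique}, and Theorems~\ref{thm:stab} and~\ref{thm:harnack} in \S\ref{sec:app}.

\section{The heat equation along a complete Ricci flow}\label{sec:heat}

Manifolds are connected, without boundary and of dimension $n\geq2$. A \emph{non-negatively curved flow} is a complete Ricci flow with $\sec\geq0$. We write $d_t$, $B_t$, $\mu_t$ for the distance, open balls and volume measure of $g(t)$, and $\Box=\partial_t-\Delta_{g(t)}$. Since $\Ric\geq0$,
\begin{equation}\label{eqn:mono}
g(t)\leq g(s),\qquad d_t\leq d_s,\qquad \mu_t\leq\mu_s\qquad\text{for }s\leq t.
\end{equation}
In particular, a Lipschitz bound with respect to $g(t)$ holds with respect to all earlier metrics.

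We will use the Riemannian convolution of Greene--Wu \cite{GW}. It approximates a Lipschitz function which is constant outside a compact set uniformly by smooth functions of the same kind. The Lipschitz constant increases by an arbitrarily small amount. A one-sided Hessian bound, valid in the barrier sense on an open set, is retained on compact subsets up to an arbitrarily small error.

In this section $g(t)$ is a non-negatively curved flow which is smooth on $M\times[s,T]$.

\begin{lma}\label{lma:mp}
Let $w$ be continuous and bounded above on $M\times[s,T]$, and let $K\geq0$. Suppose that $\Box w\leq Kw$ in the barrier sense wherever $w>0$ and $t>s$. Then $\sup w_+(\cdot,t)\leq e^{K(t-s)}\sup w_+(\cdot,s)$.
\end{lma}
\begin{proof}
Fix $x_0\in M$. The curvature is bounded on $\bar B_T(x_0,1)\times[s,T]$. Hence \cite[Lemma 8.3]{Per} gives $\Box d_t(x_0,\cdot)\geq-C$ in the barrier sense where $d_t(x_0,\cdot)\geq1$. Take a smooth convex function $\psi$ equal to $2$ on $[0,1]$ and to the identity on $[3,\infty)$. For large $C'$, the function $\varrho=\psi(d_t(x_0,\cdot))+C'(t-s)$ is positive and proper, and
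\begin{equation}\label{eqn:rho}
\Box\varrho\geq1,\qquad|\nabla\varrho|\leq1.
\end{equation}
Thus $e^{-K(t-s)}w-\e\varrho$ has no positive maximum at a time $t>s$. Let $\e\to0$.
\end{proof}

For a bounded continuous function $h$, let $P_{t,s}h$ be the solution of $\Box v=0$, $v(s)=h$, given by the minimal heat kernel. By Lemma~\ref{lma:mp} it is the only bounded solution. In particular $P_{t,s}1=1$.

\begin{lma}\label{lma:heat}
Let $h$ be bounded and continuous.
\begin{enumerate}
\item[(a)] If $h$ is $\Lambda$-Lipschitz for $g(s)$, then $P_{t,s}h$ is $\Lambda$-Lipschitz for $g(t)$. The same holds for $\R^N$-valued $h$.
\item[(b)] $|\nabla P_{t,s}h|\leq(t-s)^{-1/2}\sup|h|$.
\item[(c)] If $h\geq0$ vanishes outside a compact set $A$, then
\[
\int_M(P_{t,s}h)^2e^{2d_t(\cdot,A)}\,d\mu_t\leq e^{2(t-s)}\int_Mh^2\,d\mu_s.
\]
\end{enumerate}
\end{lma}
\begin{proof}
For (a) and (b) we may assume by approximation that $h\in C^\infty_c(M)$. Vector-valued maps are handled by pairing with unit vectors. The solution $v=P_{t,s}h$ satisfies
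\begin{equation}\label{eqn:bochner}
\Box|\nabla v|^2=-2|\nabla^2v|^2,\qquad\Box v^2=-2|\nabla v|^2.
\end{equation}
Let $\eta=\eta_0(\varrho/r)$, where $\eta_0$ is a non-increasing cut-off function equal to $1$ on $[0,1]$. By \eqref{eqn:rho}, both $|\nabla\eta|^2$ and $\Box\eta$ are at most $Cr^{-2}$. The Cauchy--Schwarz inequality then gives $\Box(\eta^2|\nabla v|^2)\leq Cr^{-2}|\nabla v|^2$. Apply Lemma~\ref{lma:mp} to $\eta^2|\nabla v|^2+Cr^{-2}v^2$ and let $r\to\infty$ to obtain (a). Now Lemma~\ref{lma:mp} applies to $2(t-s)|\nabla v|^2+v^2$ and gives (b).

Part (c) is the Davies--Gaffney estimate, cf.\ \cite{Dav}. Fix $t$. The function $\psi=d_t(\cdot,A)$ is $1$-Lipschitz for $g(\tau)$ when $\tau\leq t$. Let $v$ be the Dirichlet solution on a smooth bounded domain containing $A$. As $\scal\geq0$,
\[
\frac{d}{d\tau}\int v^2e^{2\psi}d\mu_\tau\leq\int\left(-2|\nabla v|^2+4v|\nabla v|\right)e^{2\psi}d\mu_\tau\leq2\int v^2e^{2\psi}d\mu_\tau.
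\]
Integrate in $\tau$ and let the domains exhaust $M$.
\end{proof}

The next lemma will be applied both to functions and to maps.

\begin{lma}\label{lma:energy}
Let $s<T'\leq T\leq s+1$. Suppose that $e$ is smooth and $q\geq0$ is continuous on $M\times(s,T']$, with $0\leq e\leq E$, $\Box e\leq-2q^2$ and $|\nabla e|\leq2q\sqrt e$. Then for all $x_0\in M$ and $L>0$,
\[
\int_s^{T'}\!\!\int_{B_T(x_0,L)}q^2\,d\mu_t\,dt\leq5E\,\mu_s\big(B_T(x_0,L+1)\big).
\]
\end{lma}
\begin{proof}
The function $\eta=\min\{1,(L+1-d_T(x_0,\cdot))_+\}$ is $1$-Lipschitz at all times, and
\[
\frac{d}{dt}\int\eta^2e\,d\mu_t\leq\int\left(-2\eta^2q^2+4\eta|\nabla\eta|q\sqrt e\right)d\mu_t\leq\int\left(-\eta^2q^2+4E|\nabla\eta|^2\right)d\mu_t.
\]
Integrate in time and use \eqref{eqn:mono}.
\end{proof}

\section{The initial distance of a non-negatively curved flow}\label{sec:dist}

\subsection{Distance distortion from a degree argument}

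Fix a point $\xi$ of the unit sphere $\mathbb S^n\subset\R^{n+1}$, and let $\Lambda\geq1$. A \emph{$\Lambda$-bump supported in a compact set $A$} is a $\Lambda$-Lipschitz map $\Theta:M\to\mathbb S^n$ such that $\Theta=\xi$ outside $A$, the point $-\xi$ has exactly one preimage, and $\Theta$ is a local homeomorphism near that preimage.

\begin{lma}\label{lma:bump}
Let $(M^n,g)$ be complete with $\sec\geq0$ and $\Vol\,B(p,1)\geq v>0$. Then there is a $\Lambda(n,v)$-bump supported in a compact subset of $B(p,1)$.
\end{lma}
\begin{proof}
Otherwise there are such manifolds $(M_j,p_j)$ which carry no $j$-bump. A subsequence converges to an $n$-dimensional Alexandrov space. Choose an $(n,\delta)$-strained point of the limit within distance $1/2$ of the base point, with $\delta=\delta(n)$ small. Lift the point and its strainer to $M_j$. By \cite[\S5 and \S9]{BGP}, the associated distance coordinates map an open subset of $B(p_j,1)$ homeomorphically onto a Euclidean ball whose radius is independent of $j$. They are $\sqrt n$-Lipschitz. Compose them with a fixed bump supported inside this ball and extend by $\xi$. This gives bumps with a uniform Lipschitz constant, a contradiction.
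\end{proof}

In the next two statements, $g(t)$ is a non-negatively curved flow which is smooth on $M\times[0,T]$, and $P_t=P_{t,0}$. We first show that some point at time $t$ receives almost all of its heat from the support of a given bump.

\begin{lma}\label{lma:survive}
Let $\Theta$ be a $\Lambda$-bump for $g(0)$ supported in $A$, and put $h=\frac12(1-\langle\Theta,\xi\rangle)$. If $0<t\leq\min\{T,(100n\Lambda^2)^{-1}\}$, then there is $x\in M$ with
\[
P_th(x)\geq0.95,\qquad e^{2d_t(x,A)}\leq C(n)\Lambda^n\mu_0(A).
\]
\end{lma}
\begin{proof}
For $\tau\in[0,t]$, the map $\Theta_\tau=P_\tau\Theta:M\to\R^{n+1}$ is $\Lambda$-Lipschitz for $g(\tau)$. Hence $\Box|\Theta_\tau|^2\geq-2n\Lambda^2$, and Lemma~\ref{lma:mp} gives $|\Theta_\tau|^2\geq0.98$. So $H_\tau=\Theta_\tau/|\Theta_\tau|$ is a homotopy of $2\Lambda$-Lipschitz maps into $\mathbb S^n$ with $H_0=\Theta$. We have $P_\tau h=\frac12(1-\langle\Theta_\tau,\xi\rangle)$, and by Lemma~\ref{lma:heat}(c),
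\begin{equation}\label{eqn:DG}
\int_M(P_\tau h)^2e^{2d_\tau(\cdot,A)}\,d\mu_\tau\leq e^2\mu_0(A).
\end{equation}

We check that no degree is lost at infinity. Suppose $\langle H_\tau(z),\xi\rangle<0$. Then $P_\tau h\geq1/4$ on $B_\tau(z,1/(2\Lambda))$. By Bishop--Gromov comparison, this ball has volume at least $c(1+d_\tau(z,A))^{-n}$. Here $c>0$ may depend on the flow, $A$ and $\Lambda$, but not on $(z,\tau)$. Thus \eqref{eqn:DG} bounds $d_\tau(z,A)$, and hence $d_T(z,A)$. The preimages under $H_\tau$ of the hemisphere $\{\langle\cdot,\xi\rangle<0\}$ therefore stay in one compact set. It follows that the mod $2$ degree of $H_\tau$ over this hemisphere is defined and independent of $\tau$. At $\tau=0$ it equals one.

In particular, the image of $H_t$ contains the cap $\{\langle\cdot,\xi\rangle\leq-0.95\}$. Let $Z$ be the preimage of the cap. It is compact, $P_th\geq0.95$ on $Z$, and the Lipschitz bound gives $\mu_t(Z)\geq c(n)\Lambda^{-n}$. By \eqref{eqn:DG}, a point of $Z$ nearest to $A$ has the required properties.
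\end{proof}

To move a bump, we use the gradient flow of a semiconcave function. This is a standard tool in Alexandrov geometry, see \cite{Pet07}.

\begin{prop}\label{prop:dist}
Given $n$ and $v>0$, there are $t_0,C>0$ such that if $\mu_0(B_0(x_0,1))\geq v$, then
\[
d_0(x_0,y)\leq2d_t(x_0,y)+C\sqrt t
\]
for all $y\in M$ and $t\leq\min\{t_0,T\}$.
\end{prop}
\begin{proof}
It is enough to find $t_0,r_0$, depending only on $n$ and $v$, such that
\begin{equation}\label{eqn:far}
d_t(x_0,y)\geq r/2\quad\text{whenever}\quad r:=d_0(x_0,y)\geq r_0,\quad t\leq\min\{t_0,T\}.
\end{equation}
Indeed, by Bishop--Gromov comparison the volume hypothesis persists at scale $\sqrt{t/t_0}\leq1$. At that scale, \eqref{eqn:far} says that $d_0(x_0,y)\leq\max\{2d_t(x_0,y),r_0\sqrt{t/t_0}\}$.

We first work with the metric $g(0)$. Let $r$ be large and $\e=10^{-3}$. Let $p$ be the point at distance $1$ from $x_0$ on a minimizing geodesic to $y$. By Bishop--Gromov comparison and Lemma~\ref{lma:bump}, there is a $\Lambda(n,v)$-bump $\Theta'$ supported in some $A'\subset B_0(p,\e)$.

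\begin{claim}
There is an $8\Lambda$-bump $\Theta$ supported in some $A\subset B_0(y,r/5)$.
\end{claim}
\begin{proof}
By Hessian comparison and convolution, there is a smooth function $f$, constant outside a compact set, with
\[
\left|f-\min\{\tfrac12d_0(y,\cdot)^2,2r^2\}\right|\leq1,\qquad\nabla^2f\leq\lambda g(0),\qquad\lambda:=1+\e.
\]
The time $2$ map $\Pi$ of the flow of $\nabla f$ is a diffeomorphism with $|d\Pi|\leq e^{2\lambda}<8$. Put $\Theta=\Theta'\circ\Pi$ and $A=\Pi^{-1}(A')$. It remains to locate $A$.

Let $q\in A'$. Since $d_0(q,y)\leq r-1+\e$, we have $f(q)\leq r^2/2$ and $f(x_0)-f(q)\geq(1-\e)r-3$. Since $d_0(q,x_0)\leq1+\e$, the Hessian bound gives $f(x_0)-f(q)\leq(1+\e)|\nabla f(q)|+1$. For large $r$ we obtain $|\nabla f(q)|\geq(1-3\e)r$, and so
\begin{equation}\label{eqn:defect}
2\lambda f-|\nabla f|^2\leq7\e r^2
\end{equation}
at $q$. Along a flow line of $\nabla f$, the left-hand side has derivative
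\[
2\lambda|\nabla f|^2-2\nabla^2f(\nabla f,\nabla f)\geq0.
\]
Hence \eqref{eqn:defect} holds on the whole flow line from $z=\Pi^{-1}(q)$ to $q$. On this line $f'=|\nabla f|^2\geq2\lambda f-7\e r^2$. Integrating,
\[
f(z)\leq\tfrac72\e r^2+\tfrac12e^{-4}r^2\leq0.013\,r^2.
\]
For large $r$ this implies $d_0(y,z)<r/5$.
\end{proof}

Let $t_0=(6400n\Lambda^2)^{-1}$, and let $h,h'$ be the functions associated with $\Theta,\Theta'$ in Lemma~\ref{lma:survive}. As $\mu_0(A)\leq C(n)r^n$ and $\mu_0(A')\leq C(n)$, that lemma gives points $x,x'$ with
\[
P_th(x)\geq0.95,\qquad P_th'(x')\geq0.95,\qquad d_t(x,A)+d_t(x',A')\leq C\log r.
\]
Put $D=d_0(A,A')\geq\frac45r-2$ and $k=\min\{d_0(\cdot,A'),D\}$. Then $k$ is $1$-Lipschitz and $Dh\leq k\leq D(1-h')$. By Lemma~\ref{lma:heat}(a),
\[
d_t(x,x')\geq P_tk(x)-P_tk(x')\geq0.9D.
\]
Using \eqref{eqn:mono} and the triangle inequality, we conclude that
\[
d_t(x_0,y)\geq0.9D-C\log r-2-r/5\geq0.52\,r-C\log r-4.
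\]
This proves \eqref{eqn:far}.
\end{proof}

\subsection{Existence of the initial distance}

Recall that the $(n-1)$-dimensional Urysohn width of a compact metric space is the infimum, over continuous maps to $(n-1)$-dimensional simplicial complexes, of the largest diameter of a fibre. We use Guth's theorem \cite{Gut} in the form proved in \cite{LLNR,Pap}: there is $\e_n>0$ such that a compact metric space whose balls of radius $\rho$ all have $\mathcal H^n$-measure at most $\e_n\rho^n$ has width at most $\rho$.

\begin{prop}\label{prop:trace}
Let $g(t)$, $t\in(0,T]$, be a non-negatively curved flow. Then Theorem~\ref{thm:main}(i) holds, and $(M,d_0)$ is a proper Alexandrov space of non-negative curvature. For each $x_0\in M$ there are $t_0,C>0$ such that \eqref{eqn:intro-dist} holds for $t\leq t_0$.
\end{prop}
\begin{proof}
Let $Q\subset M$ be a closed coordinate cube. By Lebesgue's covering theorem, the width of $(Q,d_T)$ is larger than some $\rho\in(0,1)$. By \eqref{eqn:mono}, so is the width of $(Q,d_s)$ for every $s$. Hence there are points $z_s\in Q$ with $\mu_s(B_s(z_s,1))\geq v$, where $v>0$ is independent of $s$.

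Apply Proposition~\ref{prop:dist} starting at time $s$. For a fixed small $t_1$ and all $s<t_1$, it gives $d_s(z_s,y)\leq2d_{t_1}(z_s,y)+C$. For each $y$ the right-hand side is bounded in $s$. So the monotone limit $d_0=\lim_{s\to0}d_s$ is finite. By Bishop--Gromov comparison, it also follows that $\inf_{s<t_1}\mu_s(B_s(x_0,1))>0$ for each $x_0$. Applying Proposition~\ref{prop:dist} at $x_0$ and letting $s\to0$ gives \eqref{eqn:intro-dist}.

By \eqref{eqn:intro-dist}, $d_0(x_0,y)\to0$ as $y\to x_0$ in $M$. Since $d_0\geq d_T$, the distance $d_0$ is proper and induces the topology of $M$. By Dini's theorem the convergence is locally uniform. The balls $B_s(x_0,r)$ lie in the compact set $\bar B_T(x_0,r)$, so we also have pointed Gromov--Hausdorff convergence. Thus $(M,d_0)$ is geodesic and non-negatively curved.
\end{proof}

\section{Evolving the Busemann function}\label{sec:convex}

Let $g(t)$, $t\in(0,T]$, be a non-negatively curved flow and fix $x_0\in M$. Constants may now depend on the flow and on $x_0$. By Proposition~\ref{prop:trace}, after decreasing $T$ we have
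\begin{equation}\label{eqn:short}
T\leq1,\qquad d_0(x_0,\cdot)\leq2d_T(x_0,\cdot)+C.
\end{equation}
Hence $B_T(x_0,L)\subset B_s(x_0,2L+C)$, and volume comparison gives
\begin{equation}\label{eqn:vol}
\mu_s\big(B_T(x_0,L)\big)\leq CL^n\qquad\text{for all }s\in(0,T],\ L\geq1.
\end{equation}
Thus the bound in Lemma~\ref{lma:energy} is uniform as $s\to0$. The following lemma turns it into a modulus of continuity in time.

\begin{lma}\label{lma:modulus}
Given $r,E>0$, there is a non-decreasing function $\omega$ with $\omega(0+)=0$ and the following property. Let $Z$ be a Riemannian manifold, $0\leq s<T'\leq T$, and let $F:M\times[s,T']\to Z$ be continuous, and smooth for $t>s$. Suppose that each $F(\cdot,t)$ is $2$-Lipschitz for $d_0$ and that
\[
\int_s^{T'}\!\!\int_{B_0(x_0,r+1)}|\partial_tF|^2\,d\mu_T\,dt\leq E.
\]
Then $d_Z(F(x,t),F(x,s))\leq\omega(t)$ on $B_0(x_0,r)\times[s,T']$.
\end{lma}
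\begin{proof}
For $\e\leq1$, let $m(\e)>0$ be the infimum of $\mu_T(B_0(x,\e))$ over $x\in\bar B_0(x_0,r)$. Averaging the lengths of the curves $F(z,\cdot)$ over $z\in B_0(x,\e)$ gives
\[
d_Z(F(x,t),F(x,s))\leq4\e+\sqrt{Et/m(\e)}.
\]
Take the infimum over $\e$.
\end{proof}

\begin{lma}\label{lma:limit}
Let $s_j\searrow0$. Let $h_j$ be bounded functions which are $(1+1/j)$-Lipschitz for $g(s_j)$ and converge locally uniformly to $h$. Then a subsequence of $v_j=P_{t,s_j}h_j$ converges locally smoothly on $M\times(0,T]$ to a solution of $\Box v=0$ with $|\nabla v|\leq1$. The limit extends continuously to $t=0$ with $v(\cdot,0)=h$.
\end{lma}
\begin{proof}
We have $|\nabla v_j|\leq1+1/j$. By \eqref{eqn:bochner}, Lemma~\ref{lma:energy} and \eqref{eqn:vol},
\begin{equation}\label{eqn:hess}
\int_{s_j}^T\!\int_{B_T(x_0,L)}|\nabla^2v_j|^2\,d\mu_t\,dt\leq CL^n\qquad\text{for }L\geq1,
\end{equation}
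with $C$ independent of $j$ and $L$. Since $\partial_tv_j=\Delta v_j$, Lemma~\ref{lma:modulus} bounds $|v_j(\cdot,t)-h_j|$ on each compact set by some $\omega(t)$ independent of $j$. Interior parabolic estimates finish the proof.
\end{proof}

If $M$ is compact, set $b=0$. Otherwise we use, as in \cite{FLS}, the spherical Busemann function
\[
b(x)=\lim_{R\to\infty}\big(R-d_0(x,M\setminus B_0(x_0,R))\big).
\]
The expression is eventually non-increasing in $R$ and is at least $-d_0(x_0,x)$. So the limit exists locally uniformly and is $1$-Lipschitz. It depends only on $(M,d_0,x_0)$, and
\begin{equation}\label{eqn:b}
b\geq\tfrac12d_0(x_0,\cdot)-C.
\end{equation}
To see this, let $r_i=d_0(x_0,x_i)\to\infty$. After passing to a subsequence, segments $\gamma_i$ from $x_0$ to $x_i$ converge to a ray $\gamma$. Triangle comparison gives $d_0(x_i,\gamma(r_i))\leq r_id_0(\gamma_i(1),\gamma(1))=o(r_i)$. As $b(\gamma(r_i))=r_i$, we get $b(x_i)/r_i\to1$.

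\begin{prop}\label{prop:convex}
There is a continuous function $u$ on $M\times[0,T]$ with $u(\cdot,0)=b$ which is smooth for $t>0$ and satisfies
\[
\Box u=0,\qquad|\nabla u|\leq1,\qquad\nabla^2u\geq0.
\]
In particular, $u$ is non-decreasing in $t$, and $b\leq u\leq d_0(x_0,\cdot)+C$.
\end{prop}
\begin{proof}
If $M$ is compact, take $u=0$. Otherwise choose $s_j\searrow0$ so that the function $\rho_j=d_{s_j}(\cdot,M\setminus B_0(x_0,j))$ is within $1/j$ of $d_0(\cdot,M\setminus B_0(x_0,j))$. Where $\rho_j>0$, Hessian comparison gives $\nabla^2\rho_j\leq\rho_j^{-1}g(s_j)$ in the barrier sense. Convolving $j-\rho_j$, we obtain smooth functions $h_j\to b$ as in Lemma~\ref{lma:limit} such that, for large $j$,
\begin{equation}\label{eqn:init-hess}
\nabla^2h_j\geq-\frac4j\,g(s_j)\qquad\text{on }B_0(x_0,j/3).
\end{equation}
Let $u$ be a subsequential limit of $v_j=P_{t,s_j}h_j$. Only the convexity of $u$ remains to be proved.

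Let $\ell_j\geq0$ be the negative part of the lowest eigenvalue of $\nabla^2v_j$. We recall its evolution, cf.\ \cite{CLP,FLS}. The Hessian of a solution $v$ of the heat equation solves the Lichnerowicz heat equation. Take an evolving orthonormal frame which diagonalizes it at a given point, with $v_{11}=-\ell<0$ the lowest eigenvalue. Writing $K_{ik}\geq0$ for the sectional curvatures, we have
\[
\Box(-v_{11})=-2\sum_{k\neq1}K_{1k}v_{kk}\leq2\Ric_{11}\,\ell\leq\scal\cdot\ell.
\]
Thus the locally Lipschitz function $\ell_j$ satisfies
\begin{equation}\label{eqn:ell}
\Box\ell_j\leq\scal\cdot\ell_j
\end{equation}
in the barrier sense, and hence in the sense of distributions.

Fix $L\geq1$ and put
\[
\Omega=B_0(x_0,L),\qquad\rho(x,t)=d_t(x,M\setminus\Omega),\qquad\phi=\cosh\rho-1.
\]
The function $\phi$ is locally Lipschitz and is supported in the compact set $\bar\Omega$. By \eqref{eqn:mono}, $\partial_t\phi\leq0$. Moreover, $\phi$ is the infimum of $\cosh d_t(y,\cdot)-1$ over $y\notin\Omega$. So Laplacian comparison gives $\Delta\phi\leq n(\phi+1)\mathbf 1_{\bar\Omega}$ in the sense of distributions.

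We test \eqref{eqn:ell} with $\phi$. Because $\partial_t\,d\mu_t=-\scal\,d\mu_t$, the curvature term cancels. For almost every $t$,
\[
\frac{d}{dt}\int\ell_j\phi\,d\mu_t\leq-\int\langle\nabla\ell_j,\nabla\phi\rangle\,d\mu_t\leq n\int\ell_j\phi\,d\mu_t+n\int_{\bar\Omega}\ell_j\,d\mu_t.
\]
By \eqref{eqn:vol}, \eqref{eqn:hess} and the Cauchy--Schwarz inequality, the time integral of the last term is at most $CL^n$. By \eqref{eqn:init-hess} and \eqref{eqn:vol}, the value of $\int\ell_j\phi\,d\mu_t$ at $t=s_j$ tends to zero as $j\to\infty$ with $L$ fixed. Let $\ell$ be the negative part of the lowest eigenvalue of $\nabla^2u$. Gronwall's inequality yields
\[
\int_M\ell\,(\cosh\rho-1)\,d\mu_t\leq CL^n\qquad\text{for }t\in(0,T],
\]
with $C$ independent of $L$. On the other hand, \eqref{eqn:short} gives $\rho(x,t)\geq L/2-C-d_0(x_0,x)$. On any fixed compact set, $\cosh\rho$ therefore grows exponentially in $L$. Letting $L\to\infty$ shows that $\ell=0$.
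\end{proof}

The function $u$ provides a barrier which is valid down to $t=0$.

\begin{lma}\label{lma:zero}
\begin{enumerate}
\item[(a)] Let $w$ be continuous on $M\times[0,T']$, $T'\leq T$, and smooth for $t>0$. Suppose that $w\leq C(1+d_0(x_0,\cdot))$, that $w(\cdot,0)\leq0$, and that $\Box w\leq0$ wherever $w>0$. Then $w\leq0$.
\item[(b)] Let $s\in[0,T)$, and let $f:(M,d_s)\to\R^N$ be bounded and $\Lambda$-Lipschitz. There is a unique bounded solution $P_{t,s}f$ of the heat equation which is continuous up to $t=s$ with initial value $f$. It is $\Lambda$-Lipschitz for $g(t)$, and all its values lie within $\Lambda\sqrt{2n(t-s)}$ of $f(M)$.
\end{enumerate}
\end{lma}
\begin{proof}
We have $\Box(u^2+3t)\geq1$, and $u^2$ grows quadratically by \eqref{eqn:b}. If $w-\e(u^2+3t)$ were positive somewhere, it would attain a positive maximum at a positive time, which is impossible. This proves (a), and with it the uniqueness in (b) when $s=0$.

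For existence when $s=0$, we may assume that $f$ is real-valued and $\Lambda=1$. Apply Lemma~\ref{lma:limit} to $h_j(x)=\inf_y\{f(y)+d_{s_j}(x,y)\}$. Only points with $d_T(x,y)\leq2\sup|f|$ matter in the infimum, so $h_j\to f$ locally uniformly. By uniqueness $P_{t,0}$ is linear, so the Lipschitz bound extends to $\R^N$-valued maps. The case $s>0$ was treated in \S\ref{sec:heat}.

Finally, $\Box|P_{t,s}f-a|^2\geq-2n\Lambda^2$ for each $a\in\R^N$. By the maximum principle,
\[
|P_{t,s}f(x)-a|^2\geq\inf_M|f-a|^2-2n\Lambda^2(t-s).
\]
Given $(x,t)$, take $a=P_{t,s}f(x)$.
\end{proof}

\section{Harmonic map heat flow from a distance decreasing map}\label{sec:map}

\subsection{Evolution equations}

Let $g(t)$ and $\tilde g(t)$ be non-negatively curved flows on $M^n$ and $\tilde M^n$. Let $V(\cdot,t)$ be a smooth family of $\tilde g(t)$-convex functions. We consider the harmonic map heat flow with potential $V$,
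\begin{equation}\label{eqn:HM}
\partial_tF=\Delta_{g(t),\tilde g(t)}F-(\tilde\nabla V)\circ F.
\end{equation}
At a given point, choose orthonormal bases with $dF(e_i)=\lambda_i\tilde e_i$ and $\lambda_1\geq\dots\geq\lambda_n\geq0$. For $V=0$ the following computation is in \cite{BB,FLS}.

\begin{lma}\label{lma:evo}
A solution of \eqref{eqn:HM} has the following properties.
\begin{enumerate}
\item[(a)] The function $\varphi=\lambda_1^2$ satisfies $\Box\varphi\leq\varphi(\varphi-1)_+\,\scal_{\tilde g}\circ F$ in the barrier sense.
\item[(b)] If $\varphi\leq1$, then $\Box|dF|^2\leq-2|\nabla dF|^2$.
\item[(c)] If $\tilde u$ solves the heat equation along $\tilde g(t)$, then
\[
\Box(\tilde u\circ F)=\sum_k(1-\lambda_k^2)\,\tilde\nabla^2\tilde u(\tilde e_k,\tilde e_k)-\langle\tilde\nabla V,\tilde\nabla\tilde u\rangle.
\]
\end{enumerate}
\end{lma}
\begin{proof}
Extend $e_i$ by radial parallel transport in space and by $\partial_te_i=\Ric(e_i)$ in time. In the Bochner formula, the Ricci curvature of $g$ then cancels. The evolution of $\tilde g$ contributes $-2\lambda_i^2\widetilde{\Ric}_{ii}$. With $\tilde K_{ik}$ the sectional curvature of $\tilde e_i\wedge\tilde e_k$, we get
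\[
\Box|dF(e_i)|^2=-2|\nabla dF(\cdot,e_i)|^2+2\lambda_i^2\sum_{k\neq i}(\lambda_k^2-1)\tilde K_{ik}-2\lambda_i^2\,\tilde\nabla^2V(\tilde e_i,\tilde e_i).
\]
For (a), take $i=1$ and use $\tilde K_{1k}\geq0$ and $2\widetilde{\Ric}_{11}\leq\scal_{\tilde g}$. For (b), sum over $i$. Part (c) is the chain rule.
\end{proof}

\subsection{Construction of the flow}

Suppose that both flows are defined on $(0,T]$ and satisfy \eqref{eqn:short}, with base points $x_0$ and $\tilde x_0$. Let $\tilde b,\tilde u$ be the functions on $\tilde M$ given by \S\ref{sec:convex}.

\begin{prop}\label{prop:map}
Let $\Phi:(M,d_0)\to(\tilde M,\tilde d_0)$ be $1$-Lipschitz. Then there is a continuous map $F:M\times[0,T/2]\to\tilde M$ with $F(\cdot,0)=\Phi$ which is smooth for $t>0$ and satisfies
\[
\partial_tF=\Delta_{g(t),\tilde g(t)}F,\qquad F^*\tilde g(t)\leq g(t).
\]
\end{prop}
\begin{proof}
Fix $\sigma\in(0,T/2]$ and $L>\tilde u(\tilde x_0,T)$. For $t\in[0,T/2]$, put $\hat g(t)=\tilde g(t+\sigma)$ and $\hat u(t)=\tilde u(t+\sigma)$. The function $\hat u$ is smooth and proper on $\tilde M\times[0,T/2]$. It is convex in space and its minimum at each time is less than $L$, so $\hat\nabla\hat u\neq0$ where $\hat u\geq L$. We can therefore choose a smooth, convex, non-decreasing function $\chi$, vanishing on $(-\infty,L]$, such that
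\begin{equation}\label{eqn:chi}
\chi'(\hat u)|\hat\nabla\hat u|^2\geq\hat\Delta\hat u+(\hat u-L)^2\qquad\text{wherever }\hat u\geq L+1.
\end{equation}
The potential $V=\chi(\hat u)$ is convex.

Let $\Pi$ be the time $1$ map of the flow of $-\hat\nabla V(\cdot,0)$. It is $1$-Lipschitz for $\hat g(0)$ and is the identity on $\{\hat u(0)\leq L\}$. By \eqref{eqn:chi}, the quantity $y=\hat u(0)-L$ satisfies $y'\leq-y^2$ along this flow as long as $y\geq1$. Hence $\Pi(\tilde M)\subset\{\hat u(0)\leq L+1\}$.

\begin{claim}
Equation \eqref{eqn:HM}, with target $\hat g(t)$, has a solution on $M\times(0,T/2]$ which is continuous up to $t=0$ and satisfies
\[
F(\cdot,0)=\Pi\circ\Phi,\qquad F^*\hat g\leq g,\qquad\hat u\circ F\leq L+1.
\]
\end{claim}
\begin{proof}
The compact set $K=\{\tilde b\leq L+1\}$ contains $\{\hat u(t)\leq L+1\}$ for every $t$. By Nash's theorem, embed a relatively compact open neighbourhood $W$ of $K$ in $\R^N$, isometrically for $\hat g(0)$. Let $\pi$ be the normal projection onto $W$ from a tubular neighbourhood. Let $\Gamma_t=\nabla^{\hat g(t)}-\nabla^{\hat g(0)}$. For maps into $W$, equation \eqref{eqn:HM} reads
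\begin{equation}\label{eqn:ambient}
\Box F=\mathcal B:=-\tr_gD^2\pi(\nabla F,\nabla F)+\tr_g\Gamma_t(D\pi\nabla F,D\pi\nabla F)-\hat\nabla V.
\end{equation}
We evaluate $\Gamma_t$ and $\hat\nabla V$ at $\pi(F)$, and multiply $\mathcal B$ by a cut-off function of $F$ equal to one near $K$. Then $\mathcal B$ is defined for all maps into $\R^N$. It is a quadratic expression in $\nabla F$ whose coefficients are smooth, compactly supported functions of $(F,t)$.

Let $s\geq0$, and let $f:(M,d_s)\to K\subset\R^N$ be $\Lambda$-Lipschitz. Consider the integral equation
\[
F(t)=P_{t,s}f+\int_s^tP_{t,\tau}\mathcal B(\tau)\,d\tau.
\]
By Lemma~\ref{lma:heat}(b), the integral and its gradient are bounded by $2\sqrt{t-s}\,\sup|\mathcal B|$. The contraction principle, in the space of maps for which $F$ and $\nabla F$ are bounded and continuous, gives a solution for $s<t\leq\min\{s+\delta,T/2\}$. Here $\delta>0$ depends only on $\Lambda$ and the coefficients of $\mathcal B$. The solution is smooth for $t>s$ by interior regularity. By Lemma~\ref{lma:zero}(b), it attains the initial value $f$ continuously, and
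\begin{equation}\label{eqn:start}
\operatorname{dist}(F,K)\leq C\sqrt{t-s},\qquad\|dF\|_{op}\leq\Lambda+C\sqrt{t-s}
\end{equation}
uniformly on $M$. After decreasing $\delta$, the cut-off function equals one along $F$.

Following Eells--Sampson \cite{ES}, consider $E=F-\pi(F)$. This vector is normal to $W$ at $\pi(F)$. By \eqref{eqn:ambient}, $\Box E$ is tangent to $W$ there, so $\Box|E|^2\leq0$. By \eqref{eqn:start}, $\sup|E|\to0$ as $t\searrow s$. Lemma~\ref{lma:mp} gives $E=0$. Thus $F$ takes values in $W$ and solves \eqref{eqn:HM}.

We start with $s=0$ and $f=\Pi\circ\Phi$, for which $\Lambda=1$. Since $\hat g(t)\leq\hat g(0)$, \eqref{eqn:start} gives $\sup(\varphi-1)_+\to0$ as $t\searrow0$. Both $\varphi$ and the curvature of $\hat g$ on $W$ are bounded. So Lemmas~\ref{lma:evo}(a) and~\ref{lma:mp} yield $\varphi\leq1$. By Lemma~\ref{lma:evo}(c), convexity and \eqref{eqn:chi}, we have $\Box(\hat u\circ F)\leq0$ wherever $\hat u\circ F>L+1$. So $\hat u\circ F\leq L+1$ by Lemma~\ref{lma:zero}(a).

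These bounds show that $F(\cdot,t)$ maps into $K$ with a Euclidean Lipschitz constant independent of $t$. We may therefore restart with a fixed time step. The concatenation solves \eqref{eqn:ambient} weakly and has bounded gradient, so it is smooth and the same bounds apply to it. After finitely many steps we reach $T/2$.
\end{proof}

Now let $\sigma_j\to0$ and $L_j\to\infty$, and let $F_j$ be the corresponding solutions. Fix $r>0$. Lemma~\ref{lma:evo}(b), Lemma~\ref{lma:energy} and \eqref{eqn:vol} give
\begin{equation}\label{eqn:tension}
\int_0^{T/2}\!\!\int_{B_0(x_0,r+1)}|\nabla dF_j|^2\,d\mu_t\,dt\leq C(r).
\end{equation}
For large $j$ we have $F_j(\cdot,0)=\Phi$ on $Q=\bar B_0(x_0,r+1)$. Let $t_j\leq T/2$ be maximal such that $\hat u\circ F_j<L_j$ on $Q\times[0,t_j)$. There the potential vanishes, so $|\partial_tF_j|\leq\sqrt n\,|\nabla dF_j|$. By \eqref{eqn:mono} and \eqref{eqn:tension}, Lemma~\ref{lma:modulus} applies with $Z=(\tilde M,\tilde g(T))$. It gives
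\begin{equation}\label{eqn:attain}
\tilde d_T\big(F_j(x,t),\Phi(x)\big)\leq\omega(t)\qquad\text{on }B_0(x_0,r)\times[0,t_j],
\end{equation}
with $\omega$ independent of $j$. Together with the Lipschitz bound, this places $F_j(Q\times[0,t_j])$ in a compact set independent of $j$. On that set $\tilde u$ is bounded. Hence $t_j=T/2$ for large $j$.

On any compact subset of $M\times(0,T/2]$, the maps $F_j$ thus eventually solve the equation without potential. They have bounded gradient, and their images lie in a fixed compact set. By interior estimates, a subsequence converges locally smoothly to a solution with $F^*\tilde g\leq g$. By \eqref{eqn:attain} it extends continuously to $t=0$ with value $\Phi$.
\end{proof}

\section{Uniqueness with $\sec\geq0$}\label{sec:unique}

We can now carry out the weighted volume comparison of \cite{FLS}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) is contained in Proposition~\ref{prop:trace}. For (ii), fix $x_0\in M$ and put $\tilde x_0=\Phi(x_0)$, so that $\tilde b\circ\Phi=b$. Assume first that $T$ is so small that \eqref{eqn:short} holds for both flows. Let $u,\tilde u$ be given by Proposition~\ref{prop:convex} and $F$ by Proposition~\ref{prop:map}.

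The function $w=u-\tilde u\circ F$ vanishes at $t=0$ and is at most $d_0(x_0,\cdot)+C$. Since $\tilde u$ is convex and $\lambda_k\leq1$, Lemma~\ref{lma:evo}(c) gives $\Box w\leq0$. By Lemma~\ref{lma:zero}(a),
\[
\tilde u\circ F\geq u\geq b\qquad\text{on }M\times[0,T/2].
\]
So $F$ is a proper homotopy starting at the homeomorphism $\Phi$. Each $F(\cdot,t)$ has mod $2$ degree one and is therefore surjective. By the area formula, for $t>0$,
\[
\int_{\tilde M}e^{-\tilde u}\,d\tilde\mu_t\leq\int_Me^{-\tilde u\circ F}\lambda_1\cdots\lambda_n\,d\mu_t\leq\int_Me^{-u}\,d\mu_t.
\]
The last integral is finite by \eqref{eqn:vol} and \eqref{eqn:b}. The same argument for $\Phi^{-1}$, with the same functions $u$ and $\tilde u$, gives the opposite inequality between the outer terms. Hence all $\lambda_k$ equal one. Thus $F(\cdot,t)$ is a local isometry, and in particular it is harmonic. It follows that $\partial_tF=0$ and $F(\cdot,t)=\Phi$. So $\Phi$ is a diffeomorphism and $\Phi^*\tilde g(t)=g(t)$ on $(0,T/2]$.

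For general $T$, let $t_1>0$ be maximal such that $\Phi^*\tilde g=g$ on $(0,t_1]$. If $t_1<T$, then the flows $g(t_1+\cdot)$ and $\tilde g(t_1+\cdot)$ have initial distances $d_{t_1}$ and $\tilde d_{t_1}$, for which $\Phi$ is an isometry. Applying the above to them contradicts the choice of $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
A non-negatively curved flow which is smooth up to $t=0$ has initial distance $d_{g(0)}$. So (i) is Theorem~\ref{thm:main} with $\Phi=\mathrm{id}$. Chen \cite[\S2]{Che} proved that every complete three-dimensional Ricci flow preserves $\sec\geq0$, without any bound on the curvature. Hence Theorem~\ref{thm:main} also gives (ii).
\end{proof}

\section{Continuous dependence and the Harnack inequality}\label{sec:app}

We use three known results.
\begin{enumerate}
\item[(A)] A complete manifold with $\Rm\in\PIC$ is the initial value of a complete Ricci flow with $\Rm\in\PIC$. For any point $x$, the flow exists at least for time $\e(n)\Vol\,B(x,1)$. See \cite{CW}.
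\item[(B)] On a complete manifold with $\sec\geq0$, one has $\int_{B(x,1)}\scal\,d\mu\leq C(n)$. See Petrunin \cite{Pet09}.
\item[(C)] Suppose a complete Ricci flow on $[0,T]$ has $\Rm\in\PIC$ and $\mu_t(B_t(x,r))\geq wr^n$ for all $t$. Then $\scal\leq C(n,w)(r^{-2}+t^{-1})$ on $B_t(x,r/4)$. This is \cite[Corollary 11.6]{Per}, as extended to $\PIC$ in \cite{CW}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
By (A), the flows $g_j(t)$ exist on a uniform interval $[0,t_0]$. We take $t_0\leq1$ so small that Proposition~\ref{prop:dist} applies. We omit the index $j$ from distances, balls and measures. Since $B_0(x_j,1)\subset B_t(x_j,1)$, (B) gives
\[
\mu_t(B_t(x_j,1))\geq\mu_t(B_0(x_j,1))\geq v-C(n)t\geq v/2
\]
after decreasing $t_0$. By (C), $|\Rm|\leq C(n,v,r)/t$ on $B_t(x_j,r)$ for every $r$. By Proposition~\ref{prop:dist},
\[
B_{t_0}(x_j,r)\subset B_0(x_j,2r+C)\subset B_t(x_j,2r+C).
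\]
So a bound of the same form holds on $B_{t_0}(x_j,r)\times(0,t_0]$. The injectivity radius of $g_j(t_0)$ at $x_j$ is bounded below by \cite{CGT}.

By the local form of Hamilton's compactness theorem \cite{Ham95}, every subsequence has a further subsequence converging to a flow $(M',g'(t),x')$, $t\in(0,t_0]$, with $\Rm\in\PIC$ and $g'(t_0)$ complete. By \eqref{eqn:mono}, every $g'(t)$ is complete. Let $\psi_j$ be the maps realizing the convergence, and let $d'_0$ be the initial distance of $g'$.

The curvature bound and \cite[Lemma 8.3]{Per} give $0\leq d_0-d_t\leq C(n,v,r)\sqrt t$ on $B_{t_0}(x_j,r)$. For each $t>0$ we have $\psi_j^*d_t\to d'_t$ locally uniformly. It follows that $\psi_j^*d_0\to d'_0$ locally uniformly. For each $r$, the images under $\psi_j$ of a fixed compact set eventually cover $B_{t_0}(x_j,r)\supset B_0(x_j,r)$. Hence $(M',d'_0,x')$ is isometric to $(X,d,x)$. By Theorem~\ref{thm:main}, the pointed limit does not depend on the subsequence.
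\end{proof}

In \cite{CW}, particular flows are obtained as limits of flows on closed manifolds, by doubling convex sets. Uniqueness allows us to approximate a given flow in this way.

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
The closed case is due to Brendle \cite{Bre} and Hamilton \cite{Ham93}, so let $M$ be non-compact. For small $s>0$, Proposition~\ref{prop:convex} provides a smooth, proper, convex function $u=u(\cdot,s)$ on $(M,g(s))$ which is bounded below. Let $\chi$ be a smooth, convex, non-decreasing function which vanishes exactly on $(-\infty,0]$. For large $j$, the function $\chi(u(x)-j)+z^2$ on $M\times\R$ is smooth, proper and convex, with minimum zero. Let $N_j$ be the component of its level set at height $1$ which contains $(x_0,1)$.

Then $N_j$ is a smooth closed hypersurface with semi-definite second fundamental form. By the Gauss equation its curvature lies in $\PIC$. It contains $\{u\leq j\}\times\{1\}$, so $(N_j,(x_0,1))$ converges smoothly to $(M,g(s),x_0)$. Let $g_j(t)$ be the Ricci flow on $N_j$ starting from the induced metric at time $s$.

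Put $v=\frac12\min_{t\in[s,T]}\mu_t(B_t(x_0,1))>0$, and let $t_0=t_0(n,v)$ be as in Theorem~\ref{thm:stab}. By that theorem and Theorem~\ref{thm:main}, the pointed flows $g_j$ converge to $g$ on $(s,s+t_0]\cap(s,T]$. If $s+t_0<T$, then the hypotheses of Theorem~\ref{thm:stab} hold again at time $s+t_0$ for large $j$, with the same $v$. After finitely many steps, we find that $g_j$ exists on $[s,T]$ for large $j$ and converges smoothly to $g$ on $(s,T]$.

Each closed flow $g_j$ satisfies \eqref{eqn:harnack} with $t-s$ in place of $t$. Let $j\to\infty$ and then $s\to0$. If $g(s)$ has non-negative curvature operator, then so does $N_j$, and Hamilton's matrix inequality passes to the limit in the same way.
\end{proof}

\end{document}
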